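\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{oss}[thm]{Remark}
\newcommand{\co}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fB}{\mathfrak B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\bO}{\mathbb O}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
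\DeclareMathOperator{\RHom}{RHom}

\title{Intersection cohomology of moduli spaces of $G$-Higgs bundles with cuspidal coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $G$ be any simple, simply connected complex group and $C$ a smooth projective curve of any genus. We compute the intersection Poincar\'e polynomial of the moduli space of meromorphic $G$-Higgs bundles on $C$ with coefficients in Lusztig's cuspidal local systems, and we show that the Hodge structure is pure. The same polynomial gives the Betti numbers of $G$-character stacks with these coefficients. For $G_2$, $F_4$ and $E_8$ the answer is expressed by tensor powers of the Nichols algebras of transpositions in $S_3$, $S_4$ and $S_5$. The main geometric step is the semismallness of a discriminant map. For $E_8$ this is the branch map of quintic covers, and we prove that it is small.
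\end{abstract}
\maketitle

\section{Introduction}

In \cite{Fe} Felisetti computed the intersection Betti numbers of the singular moduli spaces of $\mathrm{SL}_2$ and $\mathrm{GL}_2$ Higgs bundles in genus $2$, and proved that their Hodge structure is pure. The problem behind that work is to find such numbers for every group and every genus. We solve it, for all simple groups, when the coefficients are cuspidal local systems placed at marked points of the curve. These are the local systems on nilpotent orbits which cannot be obtained by induction from a Levi subgroup.

Let $G$ be simple and simply connected, with Lie algebra $\g$. Let $\bO\subset\g$ be a nilpotent orbit carrying a cuspidal local system. An $\mathfrak{sl}_2$-triple $(e,h,f)$ with $e\in\bO$ defines a grading $\g=\bigoplus\g_j$. Set
$$L=Z_G(h),\qquad V=\g_2,\qquad A=Z_L(e),\qquad r=\dim V=\dim L=\dim G-\dim\bO .$$
The group $A$ is finite. Fix $k\ge1$ cuspidal local systems $\cC_1,\dots,\cC_k$ on $\bO$, given by representations $\rho_1,\dots,\rho_k$ of $A$.

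Let $C$ have genus $g$, let $D=x_1+\dots+x_k$ be a reduced divisor, and assume $n:=2g-2+k\geq0$. Let $N$ be a line bundle of degree $-\ell$, trivialized along $D$, where either $N=\cO_C$ or $\ell$ is positive and even. Put
$$\Lambda=K_C(D)\otimes N^{-1},\qquad m=(n+\ell)\dim G-kr .$$
Let $\cM^{ss}$ be the stack of semistable pairs $(E,\Phi)$, with $E$ a $G$-bundle and $\Phi\in H^0(\ad E\otimes\Lambda)$, and let $M$ be its moduli space. The $\cC_i$ pull back to a local system $\cE$ on the locus where all $\Phi(x_i)$ lie in $\bO$. We extend it by zero. We write $M(\bO)\subset M$ for the closure of the set of polystable pairs in this locus. In the same way the $\cC_i$ define a local system $\cE$ on the character stack
$$\cM_B=\Big[\big\{(a_j,b_j,u_i)\in G^{2g}\times(\exp\bO)^k:\ \textstyle\prod[a_j,b_j]\prod u_i=1\big\}\big/G\Big].$$

The formula uses the commutative Grothendieck ring $R(A)$ of $A$-modules $W=\bigoplus_{\gamma\in A}W_\gamma$ with $aW_\gamma=W_{a\gamma a^{-1}}$. Put $\langle W\rangle=\dim W_1^A$. We place each $\rho_i$ in degree $1\in A$. Let $\mathbf H=\co[A\times A]$, with the conjugation action and with $(a,b)$ in degree $[a,b]$.

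Let $T\subset L$ be a maximal torus, $W_L$ the Weyl group, and $\lambda\in X_*(T)_{\mathbb Q}$. Let $V^+_\lambda\subset V$ and $\fl^+_\lambda\subset\fl=\g_0$ be the sums of the eigenspaces of $\lambda$ with eigenvalue in $\mathbb Z_{\ge0}$. Let $Q_\lambda\subset L$ be the connected subgroup with Lie algebra $\fl_\lambda^+$. Then
$$Y_\lambda=\{lQ_\lambda\in L/Q_\lambda:\ l^{-1}e\in V_\lambda^+\}$$
is a projective variety of the kind studied in \cite{DLP}. The group $A$ acts on it, and the map $lQ_\lambda\mapsto l\exp(2\pi i\lambda)l^{-1}\in A$ grades its cohomology. Define
\begin{equation}\label{xi}
\Xi(t)=\sum_{\lambda\in X_*(T)_{\mathbb Q}/W_L}\ \sum_i(-1)^i\,[H^i(Y_\lambda)]\ t^{\tr(\lambda|V)},\qquad
P(t)=\big\langle\,\mathbf H^{g}\,\rho_1\cdots\rho_k\;\Xi(-t)^{-n}\big\rangle .
\end{equation}
We shall see that $\Xi\in1+tR(A)[[t]]$. It depends only on $G$ and $\bO$.

\begin{thm}\label{main}
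The series $P(t)$ is a polynomial with non-negative integer coefficients.
\begin{enumerate}
\item If $\ell>0$, the Hodge structure on $IH^*(M(\bO),\cE)$ is pure, and
$$IP_t(M(\bO),\cE)=t^{\,m-(n+\ell)r}\,P(t).$$
\item If $\ell=0$, then
$$\sum_i\dim H^i_c(\cM_B,\cE)\,t^{2m-i}=\sum_i\dim H^i_c(\cM^{ss},\cE)\,t^{2m-i}=t^{\,m-nr}\,P(t).$$
\end{enumerate}
\end{thm}

For $G=\mathrm{SL}_2$ and $k$ even one finds $P(t)=2^{2g-1}\big((1+t)^n+(1-t)^n\big)$. This is the analogue of the Prym contribution in Hitchin's computation \cite{Hi}.

For $G=G_2,F_4,E_8$ the group $A$ is $S_q$ with $q=3,4,5$, and the only cuspidal representation is $\sgn$. Let $\fB_q=\bigoplus_d\fB_q^d$ be the Nichols algebra of $\co[\text{transpositions}]\otimes\sgn$. It is a cocycle twist of the Fomin--Kirillov algebra. With $[j]=1+t+\dots+t^{j-1}$, its Hilbert series is
$$[2]^2[3],\qquad [2]^2[3]^2[4]^2,\qquad [4]^4[5]^2[6]^4$$
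for $q=3,4,5$, see \cite{FK,MS,Ve}.

\begin{thm}\label{nichols}
Let $G$ be $G_2$, $F_4$ or $E_8$. Then $P(t)$ is the Hilbert series of
$$\Big(\mathbf H^{\otimes g}\otimes\fB_q^{\otimes(2g-2+k)}\otimes\sgn^{\otimes k}\Big)_1^{S_q}.$$
\end{thm}

For $E_8$, for instance, the total Betti number is asymptotic to $120^{2g-2}\cdot8294400^{\,n}$ as $g\to\infty$. The theorem also produces classes with constant coefficients on closed curves. Write $P_g$ for the polynomial $P$ in genus $g$ with $k=1$.

\begin{cor}\label{closed}
Let $G$ be $G_2$, $F_4$ or $E_8$, and let $C$ have genus $g=g_1+g_2$ with $g_1,g_2\ge1$. For every $d$, the dimension of
$$H_c^{(2g-2)(\dim G+r)-d}\big([\Hom(\pi_1(C),G)/G],\co\big)$$
is at least the coefficient of $t^d$ in $P_{g_1}(t)P_{g_2}(t)$.
\end{cor}

Two things are not achieved here. With constant coefficients we obtain only this lower bound, and not the Betti numbers themselves. For $\ell=0$ we compute the cohomology of the stacks, and we do not identify it with the intersection cohomology of their moduli spaces.

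Here is an outline of the proof. A Fourier transform trades $\Phi$ for a nilpotent section $\theta$ of $\ad E\otimes N$. We stratify by the orbit of the generic value of $\theta$ and show that only $\bO$ contributes. What remains is the cohomology of smooth proper orbifolds $X_d$ of dimension $d$, which parametrize quasimaps from $C$ to $[V/L]$. Each has a discriminant map $\beta:X_d\to\Sym^dC$.

\begin{thm}\label{small}
The map $\beta$ is semismall. For $G_2$, $F_4$ and $E_8$ it is small.
\end{thm}

Together with cleanness and Artin vanishing, this forces $H^*(X_d,\cE)$ into degree $d$. Each Betti number of the moduli space is therefore a single Euler characteristic, which can be computed locally on the curve.

For $\mathrm{GL}_n$ in the smooth case, the Betti numbers were found by Schiffmann \cite{Sc} and put in closed form by Mellit \cite{Me}. In the singular case, Mauri \cite{Ma} extended \cite{Fe} to every genus, and Davison, Hennecart and Schlegel Mejia \cite{DHS} treated $\mathrm{GL}_n$. Local coefficients in type $A$ are studied by Letellier and Scognamiglio \cite{LS}. For general $G$ there are structural results, such as cohomological integrality \cite{BDIKP} and $P=W$ \cite{Su}, but they do not give Betti numbers.

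Several of our tools are borrowed. The passage from Higgs fields to nilpotent endomorphisms, and the stratification by generic type, come from the point counts of \cite{Sc,MoS}. The towers of vector bundle stacks go back to \cite{GPHS}, and the formalism of $R(A)$ is that of Dijkgraaf--Witten theory \cite{DW}. For $G_2,F_4,E_8$ the spaces $X_d$ are the compactified Hurwitz spaces of Chang \cite{Ch}, who related them to $\fB_q$ through a theorem of Kapranov and Schechtman \cite{KS}. He proved smallness for $q=3,4$, and for $q=5$ assuming a conjecture on an Igusa zeta function. Theorem \ref{small} removes that assumption.

Section 2 recalls cuspidal local systems and proves a vanishing lemma. Section 3 describes the local structure of quasimaps. Section 4 proves Theorem \ref{small} and computes the cohomology of $X_d$. Purity is established in Section 5 and Theorem \ref{main} in Section 6. Section 7 treats $G_2$, $F_4$ and $E_8$.

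\section{Review of cuspidal local systems}

Sheaves have complex coefficients. Weights are those of mixed Hodge modules, for which on stacks we refer to \cite{Tu}. For a stack locally of finite type, $H_c^*$ means the colimit over its quasi-compact open substacks. The long exact sequence of an open-closed decomposition passes to this colimit.

An irreducible $G$-equivariant local system $\cC$ on a nilpotent orbit $\bO$ will always be extended by zero to $\g$. It is \emph{cuspidal} if
\begin{equation}\label{cusp}
H_c^*(y+\fu,\cC)=0
\end{equation}
for every proper parabolic subalgebra $\fp$ with nilradical $\fu$ and every $y\in\fp$. The dual $\cC^\vee$ is then cuspidal too. We use the following results of Lusztig \cite{L1,L2,L3,L4}; see also \cite{Mi}.

\begin{thm}\label{lusztig}
Let $\cC$ be cuspidal.
\begin{enumerate}
\item $\cC$ is clean: $\cC[\dim\bO]$ is an intersection complex. In particular $\cC$ is pure.
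\item The Fourier transform of $\cC$, for the Killing form, is isomorphic to $\cC$.
\item $\bO$ is distinguished, that is, it meets no proper Levi subalgebra. In type $A$ it is the regular orbit. In types $B,C,D$ its Jordan blocks have distinct sizes, all odd in the orthogonal case and all even in the symplectic case. In the exceptional types it is as follows.
\end{enumerate}
$$\begin{array}{c|c|c}
\bO&\text{type of }L&V\\\hline
G_2(a_1)&A_1&\Sym^3\co^2\\
F_4(a_3)&A_1A_2&\co^2\otimes\Sym^2\co^3\\
E_6(a_3)&A_1A_1A_1&(\co^2\otimes\co^2\otimes\co^2)\oplus\co^2\oplus\co^2\\
E_7(a_5)&A_1A_2A_2&(\co^2\otimes\co^3\otimes\co^3)\oplus\co^3\\
E_8(a_7)&A_3A_4&\co^4\otimes\bigwedge^2\co^5
\end{array}$$
\end{thm}

We recall some facts from \cite{CM}. Let $\bO'$ be any nilpotent orbit, with neutral element $h'$, grading $\g'_j$, and Jacobson--Morozov parabolic $P'$ with Levi factor $L'$. Then $\bO'\cap\g'_{\ge2}$ is the preimage of the open $L'$-orbit of $\g'_2$. For $v$ in that orbit, $\ad v:\g'_j\to\g'_{j+2}$ is onto for $j\ge-1$, and $(\ad v)^j:\g'_{-j}\to\g'_j$ is bijective.

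For the distinguished orbit $\bO$ the grading is even, and $Z_G(e)$ is an extension of $A$ by a unipotent group of dimension $r$. The open orbit $V^\circ=V\cap\bO\cong L/A$ is the non-vanishing locus of
$$\disc(v)=\det(\fl\to V,\ \xi\mapsto[\xi,v]),\qquad \disc(lv)=\det(l|V)\disc(v).$$

The next lemma is in the spirit of Lusztig's work on graded Lie algebras \cite{L5}.

\begin{lem}\label{res}
Let $\cC$ be cuspidal on $\bO$. Let $\cF$ be the direct image with proper supports of $\cC|_{\g'_{\ge2}}$ under $\g'_{\ge2}\to\g'_2$.
\begin{enumerate}
\item If $\bO'\ne\bO$, then $\cF=0$.
\item If $\bO'=\bO$, then $\cF$ is a shift of $\cC|_V$, and the local system $\cC|_{V^\circ}$ is clean on $V$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\co^*$ act on $\g'_j$ with weight $j-2$. Then $\cF$ is the hyperbolic localization of the pure equivariant complex $\cC$, so it is pure by \cite{Br}.

If $\bO'=\bO$, the description of $\bO\cap\g_{\geq2}$ shows that $\cF$ is a shift of $\cC|_V$. This extension by zero is therefore pure, hence an intersection complex. The same holds for $\cC^\vee$, and (2) follows.

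Suppose $\bO'\neq\bO$ and let $v\in\g'_2$. Complete $v$ to a triple $(v,h_v,f_v)$ with $h_v\in\g'_0$ and $f_v\in\g'_{-2}$; if $v=0$ take the zero triple. Put $s=h'-h_v$. If $s=0$, then $v+\g'_{\ge3}\subset\bO'$, so $\cF_v=0$.

Otherwise a multiple of $s$ generates a non-central one-parameter subgroup $S\subset L'$ fixing $v$. It has positive weights on the slice $v+\g'_2\cap\ker(\ad f_v)$, which is transversal to the $L'$-orbits. By the contraction principle the stalk $\cF_v=H^*_c(v+\g'_{\ge3},\cC)$ is pure. The spectral sequence for $S$-equivariant cohomology then degenerates:
$$H^*_{S,c}(v+\g'_{\ge3},\cC)\cong\cF_v\otimes H^*(BS).$$
The fixed locus $\g^S$ is a proper Levi subalgebra, so $S$ has no fixed point on $\bO$. The left side is thus finite dimensional, and $\cF_v=0$.
\end{proof}

\section{Local structure of quasimaps}

\subsection{An inequality between weights and roots}
Let $w$ run over the weights of $V$, with multiplicity, and $\alpha$ over all roots of $L$. Set
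$$\Delta(\lambda)=\sum_w|w(\lambda)|-\sum_\alpha|\alpha(\lambda)|.$$

\begin{prop}\label{ineq}
If $\lambda\neq0$, then $\Delta(\lambda)>0$. For $G_2$, $F_4$ and $E_8$ one also has $\Delta(\lambda)\ge2\max_\alpha\alpha(\lambda)$.
\end{prop}
\begin{proof}
The weights of $V$ span the dual of $X_*(T)_{\mathbb Q}$, because $A$ is finite. So the claim holds when all roots of $L$ vanish on $\lambda$. This covers type $A$.

\emph{Types $B,C,D$.} For a finite family $a$ of real numbers put $S(a)=\sum_{i,j}|a_i-a_j|$. Let $a,b$ have sizes $p$ and $p'\in\{p,p+1\}$, and let $x(c),y(c)$ count their members greater than $c$. Writing each absolute difference as the length of an interval gives
$$\epsilon(a,b):=\sum_{i,j}|a_i-b_j|-\frac{S(a)+S(b)}2=\int_{\mathbb R}(x-y)(x-y+p'-p)\,dc\ \ge0 .$$
The integrand also shows that $\epsilon(a,0)=0$ forces $a=0$.

Let $E_0,E_1,\dots$ be the eigenspaces of $h$ in the standard representation, with eigenvalues $0,2,4,\dots$ in the orthogonal case and $1,3,5,\dots$ in the symplectic case. Their dimensions drop by $0$ or $1$ at each step. We have
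$$\fl=\fl_0\oplus\bigoplus_{i\ge1}\mathfrak{gl}(E_i),\qquad V=V_0\oplus\bigoplus_{i\ge0}\Hom(E_i,E_{i+1}),$$
where $(\fl_0,V_0)$ is $(\mathfrak{so}(E_0),0)$ or $(\mathfrak{gl}(E_0),\Sym^2E_0)$. If $a^i$ lists the eigenvalues of $\lambda$ on $E_i$, then
$$\Delta(\lambda)=\sum_j|a^0_j|+\sum_{i\ge0}\epsilon(a^{i+1},a^i),$$
with the extra term $\frac12\epsilon(a^0,-a^0)$ in the symplectic case. This is non-negative. If it vanishes, then $a^0=0$, and inductively every $a^i=0$.

In the exceptional types we take $\lambda$ dominant for $L$. We use that $\sum|w(\lambda)|\geq\sum\pm w(\lambda)$ for any choice of signs.

\emph{Type $G_2$.} Let $x$ be the value of the positive root. The weights are $c\pm x/2$ and $c\pm3x/2$, so $\Delta\ge4x-2x$.

\emph{Type $E_6$.} Let $x,y,z$ be the values of the positive roots, where $x,y$ belong to the two summands $\co^2$. Pairing opposite weights gives
$$\sum|w(\lambda)|\ge\sum_{\pm,\pm}|x\pm y\pm z|+x+y\ge2(x+y+z)+x+y .$$
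So $\Delta\ge x+y$. If $x=y=0$, the first inequality gives $\Delta\ge2z$.

\emph{Type $E_7$.} Let $x,y,z$ be the values of the highest roots of $A_1,A_2,A_2$, where $y$ belongs to the summand $\co^3$. Then $\sum|\alpha(\lambda)|=2x+4y+4z$, and
$$\sum|w(\lambda)|\ge\sum_{i,j\in\{0,\pm1\}}|x+iy+jz|+y\ge3x+5y+4z .$$
In the last step we give the sign $-$ to $(i,j)=(-1,-1),(-1,0),(0,-1)$. So $\Delta\ge x+y$. If $x=y=0$, the first inequality gives $\Delta\ge2z$.

\emph{Type $F_4$.} The weights are $a_i+b_j+b_{j'}$, with $a_1\ge a_2$ and $b_1\ge b_2\ge b_3$. Put $x=a_1-a_2$ and $y=b_1-b_3$, so that $\sum|\alpha(\lambda)|=2x+4y$. Order the pairs $jj'$ as $11,12,22,13,23,33$. For $i=1$ give the sign $+$ to all but the last $\kappa$ pairs, and for $i=2$ to the first $\kappa$ pairs only. For $\kappa=1,2$ the signed sums are $4x+4y$ and $2x+6y$. Hence $\Delta\ge2\max(x,y)$.

\emph{Type $E_8$.} The weights are $a_i+b_j+b_{j'}$, with $a_1\ge\dots\ge a_4$, $b_1\ge\dots\ge b_5$ and $j<j'$. Put
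$$x=a_1-a_4,\quad x'=a_2-a_3,\quad y=b_1-b_5,\quad y'=b_2-b_4 .$$
Then $\sum|\alpha(\lambda)|=6x+2x'+8y+4y'$. Order the pairs as
$$12,\ 13,\ 14,\ 23,\ 15,\ 24,\ 34,\ 25,\ 35,\ 45 .$$
For $i=1,2,3,4$ give the sign $+$ to the first $10-\kappa,\ 6,\ 4,\ \kappa$ pairs respectively, and $-$ to the others. For $\kappa=1,2$ the signed sums are
$$8x+2x'+8y+4y'\qquad\text{and}\qquad6x+2x'+10y+4y' .$$
Hence $\Delta\ge2\max(x,y)$.
\end{proof}

\subsection{The local fibres}
Let $\cO=\co[[z]]$ and $K=\co((z))$. Let $\sigma$ be the automorphism $z^{1/j}\mapsto e^{2\pi i/j}z^{1/j}$ of $\overline K$. For $\gamma\in A$ define
$$F_{\gamma,d}=\{u\in L(\overline K):\ \sigma(u)=\gamma^{-1}u,\ \ u^{-1}e\in V(\cO),\ \ \mathrm{val}\disc(u^{-1}e)=d\}\big/L(\cO).$$
The first condition defines a torsor under $L(K)$, so $F_{\gamma,d}$ is a closed subset of a copy of the affine Grassmannian of $L$. Since $[V^\circ/L]=BA$, it parametrizes the extensions of the $A$-torsor with monodromy $\gamma$ on the punctured disc to a map from the disc to $[V/L]$ with discriminant of order $d$.

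The orbit map $L\to V^\circ$ is finite. Hence there is a constant $c$ such that, in a faithful representation,
\begin{equation}\label{bound}
\text{the entries of $u^{\pm1}$ have valuation at least $-cd$.}
\end{equation}
So $F_d=\bigsqcup_\gamma F_{\gamma,d}$ is a projective variety with an action of $A$. The variety $F_0$ is one point, lying over $\gamma=1$.

\begin{prop}\label{local}
\begin{enumerate}
\item The coefficient $\Xi_d$ of $t^d$ in $\Xi$ equals $\sum_i(-1)^i[H^i(F_d)]$.
\item If $d\ge1$, then $2\dim F_d\le d-1$.
\item For $G_2$, $F_4$, $E_8$ and $d\ge2$, one has $2\dim F_d\le d-2$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\co^*$ act by rescaling $z^{1/|A|}$. This action commutes with $A$. A fixed point gives a $\co^*$-equivariant $L$-torsor on the disc. In a suitable trivialization, $\co^*$ acts on it through a cocharacter of $T$. So the fixed points are the classes of the elements $u=lz^{-\lambda}$ with $l\in L$, and $\lambda$ is unique up to $W_L$.

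For such $u$ the three conditions read
$$\gamma=l\exp(2\pi i\lambda)l^{-1},\qquad l^{-1}e\in V^+_\lambda,\qquad \tr(\lambda|V)=d,$$
and the class of $u$ determines $l$ modulo $Q_\lambda$. The fixed locus is therefore the union of the $Y_\lambda$ with $\tr(\lambda|V)=d$. Localization of the Euler characteristic gives (1).

Let $u=lz^{-\lambda}$ be a fixed point and put $\theta=u^{-1}e$. The tangent space of $F_d$ at $u$ embeds in
$$\mathcal T=\{\xi\in\fl(K)/\fl(\cO):\ [\xi,\theta]\in V(\cO)\}\ \cong\ V(\cO)/[\fl(\cO),\theta],$$
which has dimension $d$. Give $z^jv$ the degree $j-\mu(\lambda)$ when $v$ has weight $\mu$. Then $\theta$ has degree $0$, and the degrees on $\mathcal T$ are proportional to the weights of $\co^*$. The part of negative degree has dimension
$$\dim\mathcal T_{<0}=\sum_{w(\lambda)>0}\lceil w(\lambda)\rceil-\sum_{\alpha(\lambda)>0}\lceil\alpha(\lambda)\rceil .$$
For $0<b<1$, the map $\ad\theta:\fl(\cO)\to V(\cO)$ is injective in degree $-b$. So at least as many positive $w(\lambda)$ as positive $\alpha(\lambda)$ are congruent to $b$ modulo $\mathbb Z$. Removing the ceilings therefore does not increase the right side. As $\sum w(\lambda)=d$, we get $\dim\mathcal T_{<0}\ge(d+\Delta(\lambda))/2$, that is,
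\begin{equation}\label{tan}
2\dim\mathcal T_{\ge0}\le d-\Delta(\lambda).
\end{equation}

In each irreducible component of $F_d$, the attracting set of some fixed component is dense. Hence $\dim F_d\le\dim\mathcal T_{\ge0}$ at some fixed point. If $d\ge1$ then $\lambda\ne0$, and (2) follows from \eqref{tan} and Proposition \ref{ineq}.

For (3) we may assume $\mathcal T_{\ge0}\ne0$. Since $\mathcal T\subset\fl(K)/\fl(\cO)$, some root then has $\alpha(\lambda)\ge1$. Proposition \ref{ineq} gives $\Delta(\lambda)\ge2$.
\end{proof}

\section{The spaces of quasimaps and proof of semismallness}

Let $X_d$ be the stack of pairs $(E,\theta)$, where $E$ is an $L$-bundle on $C$ with $\deg V_E=d$, and $\theta\in H^0(V_E)$ satisfies $\disc\theta\ne0$. Let $\beta(E,\theta)\in\Sym^dC$ be the divisor of $\disc\theta$. The following proposition is a case of orbifold quasimap theory \cite{CCK}; we recall the argument.

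\begin{prop}\label{xd}
$X_d$ is a smooth proper Deligne--Mumford stack, empty or of dimension $d$. The evaluation map $\ev:X_d\to[V/L]^k$ along $D$ is smooth.
\end{prop}
\begin{proof}
The deformation complex $[\fl_E\to V_E]$ is injective, with torsion cokernel of length $d$. So this complex and its twist by $\cO(-D)$ have hypercohomology only in degree $1$. This gives the smoothness statements and the dimension.

On the cover of $C$ defined by the $A$-torsor of $\theta$, the bundle $E$ has a rational trivialization whose poles are bounded by \eqref{bound}. Thus $X_d$ is of finite type.

Consider a family over the fraction field of a discrete valuation ring $R$. By Abhyankar's lemma, after a finite extension its $A$-torsor extends over the generic point of the special fibre. We obtain a map to $[V/L]$ defined away from finitely many closed points of the regular surface $C_R$. It extends uniquely, because $L$ is reductive and $V$ is affine. Isomorphisms extend in the same way, so $X_d$ is proper.
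\end{proof}

\begin{proof}[Proof of Theorem \ref{small}]
Consider a divisor $d_1y_1+\dots+d_sy_s$ with distinct $y_j$. Its stratum in $\Sym^dC$ has codimension $d-s$. A point of the fibre of $\beta$ is an $A$-torsor on $C\setminus\{y_j\}$ together with an extension across each $y_j$. So the reduced fibre is
\begin{equation}\label{fibre}
\Big[\Big(\bigsqcup_{\prod[a_i,b_i]\,\gamma_1\cdots\gamma_s=1}F_{\gamma_1,d_1}\times\dots\times F_{\gamma_s,d_s}\Big)\Big/A\Big],\qquad a_i,b_i,\gamma_j\in A .
\end{equation}
By Proposition \ref{local} its dimension is at most $(d-s)/2$. For $G_2,F_4,E_8$ the inequality is strict unless $s=d$.
\end{proof}

We write $\cE$ also for the sheaf $\ev^*(\boxtimes_i\cC_i|_V)$ on $X_d$.

\begin{prop}\label{middle}
$H^i(X_d,\cE)$ vanishes for $i\ne d$ and is pure of weight $d$ for $i=d$. Moreover
$$\sum_d\dim H^d(X_d,\cE)\,t^d=P(t).$$
\end{prop}
\begin{proof}
The sheaf $\cE$ is the extension by zero of a local system on $X_d^\circ=\beta^{-1}(\Sym^d(C\setminus D))$. It is clean, by Lemma \ref{res}(2) and the smoothness of $\ev$. Hence
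$$H^i_c(X_d^\circ,\cE)=H^i(X_d,\cE)=H^i(X^\circ_d,\cE),$$
and these groups are pure. Since $\beta$ is proper and semismall, $R\beta_*\cE[d]$ is perverse on the affine variety $\Sym^d(C\setminus D)$. Artin vanishing gives $H^i(X_d^\circ,\cE)=0$ for $i>d$. The same holds for $\cE^\vee$, so Poincar\'e duality gives $H^i_c(X_d^\circ,\cE)=0$ for $i<d$.

It remains to compute the Euler characteristic. By \eqref{fibre} and Proposition \ref{local}(1), the stalk of $R\beta_*\cE$ at a divisor $\sum d_jy_j$ disjoint from $D$ has Euler characteristic $\langle\mathbf H^g\rho_1\cdots\rho_k\,\Xi_{d_1}\cdots\Xi_{d_s}\rangle$. The space of $s$ distinct ordered points of $C\setminus D$ has Euler characteristic $s!\binom{-n}{s}$. Summing over the strata,
$$\sum_d\chi(X_d,\cE)\,t^d=\sum_{s\geq 0}\binom{-n}{s}\big\langle\mathbf H^g\rho_1\cdots\rho_k\,(\Xi(t)-1)^s\big\rangle=P(-t).\qedhere$$
\end{proof}

\section{Purity of the intersection cohomology}

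In this section $\ell>0$. Let $\pi:\cM^{ss}\to M$ be the good moduli space. Kinjo \cite[Theorem 1.1]{Ki} proved that for the good moduli space of a finite type stack with affine diagonal, $R\pi_*$ commutes with base change and preserves purity.

Let $M^\circ\subset M$ be the set of polystable pairs with all $\Phi(x_i)\in\bO$. A torus of automorphisms of such a pair embeds in the centralizer of $\Phi(x_1)$, so it is trivial. The reductive automorphism group is therefore finite, and $\pi$ is a coarse moduli map over $M^\circ$. By definition, $IH^*(M(\bO),\cE)$ is the cohomology of the intermediate extension of $\pi_*\cE$ from $M^\circ$, in the grading starting from $0$.

\begin{prop}\label{pure}
$IH^j(M(\bO),\cE)$ is pure of weight $j$, and it is dual to $H_c^{2m-j}(\cM^{ss},\cE^\vee)$.
\end{prop}
\begin{proof}
The obstruction space of $\ev:\cM^{ss}\to[\g/G]^k$ is dual to the space of sections of $\ad E\otimes N$ commuting with $\Phi$. This space is zero, because $\ad E\otimes N$ is a semistable Higgs bundle of negative slope. So $\ev$ is smooth. By cleanness, $\cE$ is pure and its Verdier dual is $\cE^\vee[2m]$. Hence $R\pi_*\cE$ is pure, and $H^j(\cM^{ss},\cE)$ is dual to $H_c^{2m-j}(\cM^{ss},\cE^\vee)$.

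Let $y$ be a polystable pair with automorphism group $H$. By Luna's slice theorem the fibre of $\pi$ through $y$ is $[Z/H]$, where $Z$ is the null cone of a representation of $H$. Choose a norm invariant under a maximal compact subgroup. By the Kempf--Ness theorem it has no critical point on any $H$-orbit in $Z\setminus\{0\}$. So it has no stratified critical point there, and $H^*(Z,\cE)=\cE_y$. By base change the stalk of $R\pi_*\cE$ at $y$ is $H^*(BH,\cE_y)$, which vanishes if $y\notin M^\circ$.

Thus the semisimple complex $R\pi_*\cE$ has no summand supported outside $M^\circ$. It is therefore the intermediate extension, and $IH^*(M(\bO),\cE)=H^*(\cM^{ss},\cE)$.

For purity we argue as in \cite[Section 5]{Fe}. The Hitchin map is proper \cite{Fa}, so the direct image of $R\pi_*\cE$ on the Hitchin base is pure. It is equivariant for the contracting action induced by $\Phi\mapsto t^2\Phi$. Its global cohomology, which has weights $\geq j$ in degree $j$, then equals its stalk at the origin, which has weights $\le j$.
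\end{proof}

\section{Cohomology of the moduli spaces}

Let $\cM^0$ be the stack of all pairs $(E,\Phi)$, with no stability condition. When $\ell=0$, let $\cM^1$ be the stack of $G$-bundles with a connection having logarithmic poles on $D$. Let $\cN$ be the stack of pairs $(E,\theta)$ with $\theta\in H^0(\ad E\otimes N)$. Values or residues along $D$ map each of these stacks to $[\g/G]^k$, and $\cE$ always denotes the pull-back of $\boxtimes\,\cC_i$.

\subsection{Fourier transform}

\begin{prop}\label{fourier}
For $\varepsilon=0,1$ the space $H_c^*(\cM^\varepsilon,\cE)$ is finite dimensional in each degree, and
$$H^i_c(\cM^\varepsilon,\cE)\cong H_c^{\,i-(n+2\ell)\dim G}(\cN,\cE).$$
\end{prop}
\begin{proof}
We first reduce to finite type. Outside a bounded family, a $G$-bundle $E$ has a reduction to a maximal parabolic for which all slopes of $\fu_E$ are as large as we please. Then every $\Phi$, $\theta$ or logarithmic connection on $E$ preserves this reduction. Moreover $H^0(\fu_E\otimes\Lambda)$ and $H^0(\fu_E\otimes N)$ surject onto the fibres along $D$. By \eqref{cusp}, each orbit of these vector spaces, acting by translation, has $H^*_c(-,\cE)=0$. So we may restrict both sides to a quasi-compact open substack $B\subset\mathrm{Bun}_G$.

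Choose an effective divisor $S$ of degree $s$, disjoint from $D$, with $H^0(\ad E\otimes N(-S))=0$ for all $E\in B$. Let $\mathcal W\to B$ be defined like $\cM^\varepsilon$, but allowing further poles bounded by $S$. It is a torsor under the vector bundle $W$ with fibres $H^0(\ad E\otimes\Lambda(S))$, whose rank is $(n+\ell+s+1-g)\dim G$. Polar parts give an affine map
$$a:\mathcal W\to Q=Q_D\oplus Q_S,\qquad Q_E=H^0\big(\ad E\otimes\Lambda(S)|_{D+S}\big).$$
The sheaf $\cE$ on $\cM^\varepsilon\subset\mathcal W$ is $a^*((\boxtimes\,\cC_i)\boxtimes\delta_0)$. The dual bundle $Q^*$ has fibres $H^0(\ad E\otimes N|_{D+S})$. By Serre duality, the annihilator of the image of $W$ is $\cN|_B\subset Q^*$.

We now work with holonomic $D$-modules and the exponential kernel. By Theorem \ref{lusztig}(2),
$$(\boxtimes\,\cC_i)\boxtimes\delta_0\cong \mathrm{pr}_{Q!}\Big(\big((\boxtimes\,\cC_i)\boxtimes\co_{Q_S^*}\big)\otimes\exp\langle\ ,\ \rangle\Big)[(k+2s)\dim G].$$
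Pull back by $a$ and integrate along $\mathcal W$ first. This restricts the complex to $\cN|_B$, shifts it by $-2\operatorname{rank}W$, and twists it by $\exp\psi$. Here $\psi(E,\theta)=\langle a(\nabla),\theta\rangle$ for any $\nabla\in\mathcal W_E$. The total shift is $-(n+2\ell)\dim G$.

It remains to see that $\psi=0$ on the support of $\cE$. For $\varepsilon=0$ take $\nabla=0$. For $\varepsilon=1$ we use Weil's classical argument. We have
$$\psi=\sum_{y\in C}\mathrm{Res}_y\langle\nabla-\nabla_y,\theta\rangle,$$
where $\nabla_y$ is any holomorphic connection near $y$. By the residue theorem, $\nabla$ may be replaced by any meromorphic connection. The invariant polynomials of $\theta$ are constant and vanish at $x_1$, so $\theta$ is nilpotent. It therefore lies in the nilradical of a Borel reduction of $E$. If $\nabla$ and the $\nabla_y$ preserve this reduction, every term vanishes.
\end{proof}

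\subsection{Parabolic reductions}
Let $\g=\bigoplus\g'_j$ be the grading by a cocharacter, with parabolic $P'$ and Levi factor $L'$. Fix $b\in\{0,2\}$ and a line bundle $\Lambda'$ trivialized along $D$. Let $\mathcal P$ be the stack of $P'$-bundles with a section of $\g'_{\ge b}\otimes\Lambda'$. Let $\mathcal X$ be the stack of $L'$-bundles $E$ with a section $\phi$ of $\g'_{b}\otimes\Lambda'$, and let $p:\mathcal P\to\mathcal X$ be the projection. For $j>0$ consider the complex, in degrees $0$ and $1$,
$$\cK_j=\big[(\g'_j)_E\xrightarrow{\ \ad\phi\ }(\g'_{j+b})_E\otimes\Lambda'\big].$$

\begin{lem}\label{tower}
Over the open substack of $\mathcal X$ where all $\mathbb H^2(\cK_j(-D))$ vanish,
$$Rp_!\cE\cong\ev^*(\boxtimes_i\cF_i)[-2c](-c),\qquad c=-\sum_{j>0}\chi(\cK_j(-D)).$$
Here $\cF_i$ is the direct image with proper supports of $\cC_i$ under $[\g'_{\ge b}/P']\to[\g'_b/L']$.
\end{lem}
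\begin{proof}
Let $U_j\subset P'$ have Lie algebra $\g'_{\ge j}$, and put $\mathcal Y_j=[(\g'_{\ge b}/\g'_{\ge b+j})/(P'/U_j)]$. The map $\mathcal Y_{j+1}\to\mathcal Y_j$ is a torsor under the vector bundle stack $[\g'_{j+b}/\g'_j]$. Suppose we are given a $\Lambda'$-twisted map $C\to\mathcal Y_j$ and a lift of it along $D$. The obstruction to extending this lift to $C$ lies in $\mathbb H^2(\cK_j(-D))=0$. The extensions form a torsor under the vector bundle stack $[\mathbb H^1/\mathbb H^0]$ of $\cK_j(-D)$. So
$$\mathcal P\longrightarrow\mathcal X\times_{[\g'_b/L']^k}[\g'_{\ge b}/P']^k$$
is a tower of such torsors, of total rank $c$. The sheaf $\cE$ is pulled back along this map, and the claim follows by base change.
\end{proof}

\subsection{The unstable locus}
\begin{prop}\label{unstable}
$H_c^*(\cM^{ss},\cE)\cong H_c^*(\cM^0,\cE)$.
\end{prop}
\begin{proof}
The stack $\cM^0$ is exhausted by open finite unions of Harder--Narasimhan strata \cite{DP}. Up to universal homeomorphism, an unstable stratum is the preimage under $p$ of a stack of semistable $L'$-Higgs bundles, where $P'\ne G$, $b=0$ and $\Lambda'=\Lambda$. The degree is such that $(\g'_{-j})_E$ is a sum of semistable Higgs bundles of negative slope for every $j>0$.

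The space $\mathbb H^2(\cK_j(-D))$ is dual to the space of sections of $(\g'_{-j})_E\otimes N$ killed by $\ad\phi$, so it vanishes. By \eqref{cusp} we have $\cF_i=0$. Lemma \ref{tower} shows that the stratum contributes nothing.
\end{proof}

\subsection{Stratification by generic type}
\begin{prop}\label{nilp}
For every integer $d$,
$$H_c^{\,(2g-2)r-\ell\dim\bO-d}(\cN,\cE)\cong H^d(X_d,\cE),$$
where $X_d=\emptyset$ for $d<0$.
\end{prop}
\begin{proof}
On the support of $\cE$ the section $\theta$ is nilpotent. Let $\cN_{\bO'}$ be the locally closed substack where its generic value lies in the nilpotent orbit $\bO'$. The Jacobson--Morozov parabolic of $\theta$ gives a reduction of $E$ to $P'$, first generically and then on all of $C$.

Take $b=2$ and $\Lambda'=N$. Let $\mathcal X^\circ\subset\mathcal X$ be the open substack where $\phi$ is generically in the open orbit. Then $p^{-1}(\mathcal X^\circ)\to\cN_{\bO'}$ is representable and is an equivalence on geometric points.

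To compare cohomology we stratify further by $\nu=\deg(\g'_{>0})_E$. The map $(\ad\phi)^j:(\g'_{-j})_E\to(\g'_j)_E\otimes N^j$ is generically bijective, so $\nu\geq0$. Consider a specialization inside $\cN_{\bO'}$. The flat limit of the subbundle $(\g'_{>0})_E\subset\ad E$ is a subsheaf of full rank of the corresponding subbundle on the special fibre. So $\nu$ can only increase, and if it stays the same the reduction extends. It follows that the loci $\{\nu\le\nu_0\}$ are open and exhaust $\cN_{\bO'}$. Over each locus $\{\nu=\nu_0\}$ the map from $p^{-1}(\mathcal X^\circ)$ is proper, hence a universal homeomorphism.

Over $\mathcal X^\circ$ the differential of $\cK_j$ is generically onto, so $\mathbb H^2(\cK_j(-D))=0$ and Lemma \ref{tower} applies.

If $\bO'\ne\bO$, then $\cF_i=0$ by Lemma \ref{res}(1). Hence $H^*_c(\cN_{\bO'},\cE)=0$.

Let $\bO'=\bO$. The central cocharacter $h$ of $L$ acts on $V$ with weight $2$. Twisting by a square root of $N$ along $h$ identifies $\mathcal X^\circ$ with $\bigsqcup_dX_d$, where $d=\deg(V_E\otimes N)$. By Lemma \ref{res}(2) we have $\cF_i=\cC_i|_V[2r](r)$. So over $X_d$ we get $Rp_!\cE=\cE[2c_d](c_d)$, with
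$$c_d=\sum_{j>0}\chi(\cK_j)=\chi(V_E)+\ell\dim\g_{\ge4}=d+(1-g)r+\tfrac12\ell\dim\bO .$$
By Proposition \ref{middle}, $X_d$ contributes only in degree $d-2c_d=(2g-2)r-\ell\dim\bO-d$, and its contribution is pure of that weight. The long exact sequences of the stratification by $\nu$ therefore split.
\end{proof}

\subsection{End of the computation}
\begin{proof}[Proof of Theorem \ref{main}]
Propositions \ref{fourier}, \ref{unstable} and \ref{nilp} give, for all integers $d$,
\begin{equation}\label{key}
H_c^{\,m+(n+\ell)r-d}(\cM^{ss},\cE)\cong H^d(X_d,\cE).
\end{equation}
The local system $\cE^\vee$ is the complex conjugate of $\cE$, so the two have the same Betti numbers. Part (1) now follows from Propositions \ref{middle} and \ref{pure}. Since $P$ does not depend on $\ell$, part (1) also shows that it is a polynomial with non-negative integer coefficients.

Let $\ell=0$. The formula for $\cM^{ss}$ is \eqref{key}. By Proposition \ref{fourier} the same formula holds for $\cM^1$, hence for its substack of connections with residues in $\bO$. As these residues are nilpotent, Deligne's canonical extension \cite{De} identifies the analytification of this substack with that of $\cM_B$. A residue $y$ corresponds to the monodromy $\exp(-2\pi iy)$ on the nearby fibre. Equivariant local systems on $\bO$ are invariant under scaling, so the sheaves $\cE$ correspond. This proves (2).
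\end{proof}

\begin{oss}\label{diag}
The ring $R(A)\otimes\co$ is semisimple. Its characters are indexed by conjugacy classes of pairs $(a,\chi)$, with $a\in A$ and $\chi$ an irreducible character of $Z_A(a)$:
$$W\longmapsto W_{a,\chi}=\sum_{\gamma\in Z_A(a)}\frac{\chi(\gamma)}{\chi(1)}\tr(a|W_\gamma).$$
Orthogonality of characters and Frobenius' formula for commutators turn \eqref{xi} into the finite sum
$$P(t)=\sum_{(a,\chi)}\Big(\frac{|Z_A(a)|}{\chi(1)}\Big)^{2g-2}\ \prod_{i=1}^k\tr\rho_i(a)\ \ \Xi_{a,\chi}(-t)^{2-2g-k}.$$
\end{oss}

\section{The groups $G_2$, $F_4$ and $E_8$}

\subsection{Nichols algebras}
For these groups $(L,V)$ is the space parametrizing cubic, quartic or quintic rings, and $\disc$ is the discriminant. Over reduced divisors, quasimaps to $[V/L]$ are the same as simply branched covers of degree $q$, see \cite{Ch}.

Let $\mathcal L_d$ be the local system on the configuration space of $d$ points of $\mathbb A^1$ given by the Hurwitz action on $d$-tuples of transpositions. Normalize its intermediate extension to $\Sym^d\mathbb A^1$ to start in degree $0$. By Kapranov and Schechtman \cite[Section 3.3]{KS}, the stalk at the origin has cohomology
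\begin{equation}\label{ks}
H^j\cong\operatorname{Tor}^{\fB_q}_{d-j,\,d}(\co,\co)\otimes\sgn^{\otimes d}
\end{equation}
as an $S_q$-graded $S_q$-module. The twist by $\sgn$ converts the action on $\fB_q$ into conjugation of tuples; compare \cite[Section 1.1.3]{Ch}.

\begin{proof}[Proof of Theorem \ref{nichols}]
Consider Chang's space of quasimaps on $\mathbb A^1$ marked at infinity. It is smooth of dimension $d$ and proper over $\Sym^d\mathbb A^1$; these facts are unconditional in \cite{Ch}. Its fibres are unions of products of the $F_{\gamma,d_j}$, and its central fibre is $F_d$. By Proposition \ref{local}(3) the map to $\Sym^d\mathbb A^1$ is small. So the direct image of the constant sheaf is the intermediate extension of $\mathcal L_d$, and $H^j(F_d)$ is given by \eqref{ks}.

By the bar complex, $\sum_{i,d}(-1)^i[\operatorname{Tor}_{i,d}]t^d$ is the inverse of $\sum_d[\fB_q^d]t^d$ in $R(S_q)[[t]]$. Proposition \ref{local}(1) then gives
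$$\Xi(-t)^{-1}=\sum_d[\fB_q^d\otimes\sgn^{\otimes d}]\,t^d .$$
Commutators are even permutations, and $\fB^d_q$ lies over permutations of sign $(-1)^d$. So only even powers of $t$ survive in \eqref{xi}, and the factors $\sgn^{\otimes d}$ may be dropped.
\end{proof}

In Remark \ref{diag} the two dominant terms are $(1,1)$ and $(1,\sgn)$. They involve the Hilbert series of $\fB_q$ at $t$ and at $-t$, and the second vanishes at $t=1$. This gives the asymptotics stated in the introduction.

For $G_2$, the graded pieces of $\fB_3$ have dimensions $1,3,4,3,1$. Evaluating the eight characters on them gives
\begin{align*}
P(t)={}&6^{2g-2}\sum_\pm\big((1\pm t)^2(1\pm t+t^2)\big)^n+(-1)^k\,2^{2g-2}\sum_\pm\big((1\pm t)(1\pm t^3)\big)^n\\
&+2\cdot3^{2g-2}\big((1-t^2)^{2n}+(1+t^2+t^4)^n\big).
\end{align*}
For $(g,k)=(1,1)$ this is $4+6t^2+4t^4$. For $(g,k)=(0,4)$ it is $1+t^2+6t^4+t^6+t^8$.

\subsection{Closed curves}
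We now transport $\cC$ to the class $\exp\bO\subset G$. It is self-dual and invariant under inversion.

\begin{lem}\label{split}
Every bounded constructible complex $\cF$ of geometric origin on $[G/G]$ splits as $(U\otimes\cC)\oplus\cF'$, where $U$ is a graded vector space and $H_c^*([G/G],\cF'\otimes\cC)=0$.
\end{lem}
\begin{proof}
We have $\RHom(\cC,\cC)=H^*(BZ_G(e))=\co$. By d\'evissage and duality, it suffices to show that $\RHom(\cC,\mathcal A)=\RHom(\mathcal A,\cC)=0$ for every simple perverse sheaf $\mathcal A$ of geometric origin which is not a shift of $\cC$.

Suppose some proper parabolic restriction of $\mathcal A$ is non-zero. Parabolic restriction and induction are $t$-exact \cite{BY}. So by adjunction and the decomposition theorem, $\mathcal A$ is a summand of an induced sheaf. Both vanishings follow by adjunction, since the proper parabolic restrictions of $\cC$ are zero.

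Otherwise $\mathcal A$ is cuspidal. By \cite{L2} it is then the clean extension of a local system on a single conjugacy class, and again both vanishings follow.
\end{proof}

\begin{proof}[Proof of Corollary \ref{closed}]
Let $\mu_1:G^{2g_1}\to G$ be the product of commutators, and let $\mu_2:G^{2g_2}\to G$ be the inverse of that product. Then $\Hom(\pi_1(C),G)$ is the fibre product of $\mu_1$ and $\mu_2$. The cohomology in question is therefore that of $R\mu_{1!}\co\otimes R\mu_{2!}\co$ on $[G/G]$, with compact supports.

Apply Lemma \ref{split} to the two factors, with multiplicity spaces $U_1$ and $U_2$. Since $H^*_c(BZ_G(e))=\co[2r]$, we obtain a direct summand $U_1\otimes U_2[2r]$. For the same reason $U_i[2r]=H_c^*(\cM_B,\cE)$, where $\cM_B$ is taken in genus $g_i$ with one puncture.

By Theorem \ref{main}(2), the coefficient of $t^{d_i}$ in $P_{g_i}$ is the dimension of this last space in degree $(2g_i-1)(\dim G+r)-r-d_i$. Adding the two degrees and then $2r$ gives $(2g-2)(\dim G+r)-d_1-d_2$, as claimed.
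\end{proof}

\end{document}
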